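\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\Sn{\mathbb S^{n-1}}
\def\one{\mathbf 1}
\def\jj{\mathbf j}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}

\title[Rough maximal operators below $L\log L$]{Weak type $(1,1)$ estimates for rough maximal operators below $L\log L$ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the rough maximal operator $M_\Omega$ on $L^1(\R^n)$. For normalized kernels that are essentially constant at angular scale $\delta$, the theorem of Christ and Rubio de Francia gives a weak $(1,1)$ norm of order $\log(1/\delta)$. We lower this to $(\log(1/\delta))^{1-1/n}$ in every dimension. As consequences we obtain the weak type $(1,1)$ for new classes of kernels outside $L\log L$, and almost everywhere convergence of rough averages when both the kernel and the function belong to $L(\log L)^\alpha$ with $\alpha>\frac{n-1}{2n-1}$.
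\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $n\geq2$ and let $\Omega\in L^1(\Sn)$ be homogeneous of degree zero. The rough maximal operator is
$$M_\Omega f(x)=\sup_{t>0}\frac1{t^n}\int_{|y|<t}|\Omega(y)f(x-y)|\,dy.$$
It is bounded on $L^p(\R^n)$ for $p>1$ by the method of rotations \cite{CZ}. At $p=1$ the classical result is the inequality of Christ and Rubio de Francia \cite{CR},
\begin{equation}\label{CR}
\|M_\Omega f\|_{L^{1,\infty}}\leq C_n\Big(1+\int_{\Sn}|\Omega|\log(2+|\Omega|)\,d\sigma\Big)\|f\|_{L^1}.
\end{equation}
It followed the work of R.~Fefferman \cite{F}, who assumed an $L^1$-Dini or entropy condition, and that of Christ \cite{C} in the plane.

Hoang, Moen, and P\'erez \cite{HMP} obtained endpoint estimates at the cost of a derivative. For $\Omega\in L^{n,\infty}(\Sn)$ they bound $M_\Omega f$, and also the maximal rough singular integral $T^\star_\Omega f$ when $\Omega$ has mean zero, by the Riesz potential $I_1(|\nabla f|)$. They point to the endpoint without a derivative as the hard part of the theory. For mean zero kernels in $L\log L$ this endpoint is now settled, for $T_\Omega$ by Seeger \cite{Se} and for $T_\Omega^\star$ by Lai \cite{L}.

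What remains is the role of the logarithm. Stein \cite[Chapter II, \S5.19]{St} asked whether it can be removed from \eqref{CR}. Chen, Ji, and Wang \cite{CJW} and Sun \cite{Su} recently showed that it cannot; the weak type can fail for a kernel lying in $L(\log\log L)^\beta$ for every $\beta<1$ (see also \cite{ZJ}). In the positive direction, Chen and Ji \cite{CJ} enlarged $L\log L$ by a space defined through Hausdorff content, and it is shown in \cite{CJW} that $L(\log L)^{1/2}$ suffices in the plane. To our knowledge the power of the logarithm has not been lowered in any dimension $n\geq3$.

The question has a simple quantitative form. Let $B(\theta,\delta)=\{\theta'\in\Sn:|\theta'-\theta|<\delta\}$, and for a finite measure or integrable function $\nu$ on $\Sn$ put
$$A_\delta\nu(\theta)=\frac{\nu(B(\theta,\delta))}{\sigma(B(\theta,\delta))}.$$
For example, if $\nu$ is a sum of point masses, then $A_\delta\nu$ is a sum of bumps on arbitrarily placed caps of radius $\delta$. If $\nu$ is a probability measure, \eqref{CR} bounds the weak $(1,1)$ norm of $M_{A_\delta\nu}$ by $C\log(1/\delta)$. By Fatou's lemma and the counterexamples above, there is no bound independent of $\delta$.

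\subsection{The main estimate and its consequences}
We write $n'=\frac n{n-1}$, and $\|\nu\|$ for the total mass of $\nu$. Our main theorem gains a power of the logarithm in every dimension.

\begin{theorem}\label{main}
Suppose $0<\delta\leq\frac12$, $\nu$ is a finite positive measure on $\Sn$, and $|\Omega|\leq A_\delta\nu$. Then
$$\|M_\Omega f\|_{L^{1,\infty}(\R^n)}\leq C_n\Big(\log\frac1\delta\Big)^{\frac1{n'}}\|\nu\|\,\|f\|_{L^1(\R^n)}.$$
\end{theorem}

When $n=2$ this is contained in \cite{CJW}. Summing over the scales $\delta$ gives new classes of kernels.

\begin{corollary}\label{kernels}
Let $\alpha>\frac1{n'}$ and $\Omega\in L^1(\Sn)$. Then $M_\Omega$ is of weak type $(1,1)$ under any one of the following conditions.
\begin{itemize}
\item[(a)] $\|\Omega-A_\delta\Omega\|_{L^1}\leq K(\log\frac1\delta)^{-\alpha}$ for $0<\delta\leq\frac12$.
\item[(b)] There are caps $B_i$ of radii $r_i\leq2$ and numbers $c_i\geq0$ with
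$$|\Omega|\leq\sum_ic_i\frac{\one_{B_i}}{\sigma(B_i)},\qquad\sum_ic_i\Big(\log\frac4{r_i}\Big)^\alpha<\infty.$$
\item[(c)] $\Omega\in L(\log L)^\alpha$, and there are $d,K>0$ such that for all $t\geq2$ the $t^{-d}$-neighborhood of $\{|\Omega|>t\}$ has measure at most $K\sigma(\{|\Omega|>t/K\})$.
\end{itemize}
\end{corollary}

A modulus of continuity of the form in (a) satisfies the Dini condition only if $\alpha>1$. For $\alpha<1$ the corollary covers kernels that belong to no space $L(\log L)^\beta$ with $\beta>\alpha$ (see Remark \ref{example}).

Our second consequence assumes nothing about $\Omega$ except its size. The method of rotations handles $\Omega\in L^1$ with $f\in L\log L$, and \eqref{CR} handles $\Omega\in L\log L$ with $f\in L^1$. Each spends one full logarithm. We show that less is needed when the logarithm is shared.

\begin{theorem}\label{orlicz}
Suppose $0<\alpha,\beta<1$ satisfy $\alpha+n'\beta>1$ and $n'\alpha+\beta>1$. If $\Omega\in L(\log L)^\alpha(\Sn)$, then for all $\lambda>0$
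$$|\{M_\Omega f>\lambda\}|\leq C_{\Omega,\alpha,\beta}\int_{\R^n}\frac{|f|}\lambda\log^\beta\Big(e+\frac{|f|}\lambda\Big)\,dx.$$
In particular this holds when $\alpha=\beta>\frac{n-1}{2n-1}$.
\end{theorem}

\begin{remark}
These results fall short of the weak type $(1,1)$ for \emph{every} $\Omega\in L(\log L)^\alpha$ with some $\alpha<1$ when $n\geq3$. Our bound depends on the angular resolution of a majorant of $\Omega$ rather than on its height. We do not claim that the exponent $1/n'$ in Theorem \ref{main} is optimal. The proof uses positivity and does not treat $T_\Omega$.
\end{remark}

The proof of Theorem \ref{main} reduces the weak type inequality to an estimate for lines, in which all the relevant lengths are treated at once. Put $m=n-1$ and write points of $\R^n$ as $(s,x)\in\R\times\R^m$. For $g\geq0$ define the Nikodym-type maximal function
$$\mathcal Ng(a)=\sup_{v\in\R^m,\,|v|\leq1}\int_\R\int_{|b|\leq2}g(s,a+sv+b)\,db\,\frac{ds}{|s|},\qquad a\in\R^m.$$

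\begin{lemma}\label{nik}
There are constants $C_0,C$, depending only on $n$, with the following property. If $R\geq2$ and $g:\R^n\to[0,1]$ is upper semicontinuous with compact support in $\{1\leq|s|\leq R\}$, then
$$|\{a\in\R^m:\mathcal Ng(a)>\Lambda\}|\leq C\,\frac{(\log R)^{n-1}}{\Lambda^n}\iint g(s,x)^n\,\frac{dx\,ds}{|s|},\qquad\Lambda\geq C_0.$$
\end{lemma}

\begin{remark}
After a projective change of variables, Lemma \ref{nik} is a form of the Kakeya maximal inequality, which for $n=2$ is due to C\'ordoba \cite{Co}. A Kakeya maximal inequality in all dimensions appears in OpenAI's preprint on local smoothing \cite{OAI}; see also the exposition of Wang \cite{W}. The idea of passing to a quaternionic space and using a fully nonlinear elliptic equation there comes from that work, and we make no claim to it. The $L^n$ bound stated in \cite{OAI} carries the power $2/n'\geq1$ of the logarithm, which would not improve on \eqref{CR}. We need the power $1/n'$, so we prove Lemma \ref{nik} in full and use no result of \cite{OAI,W}.
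\end{remark}

Section \ref{proofs} contains the preliminaries and the proofs of Theorem \ref{main} and Lemma \ref{nik}. Corollary \ref{kernels} is proved in Section \ref{regularity} and Theorem \ref{orlicz} in Section \ref{size}. In Section \ref{diff} we record a differentiation theorem and a Sobolev inequality.

\section{Proofs of the main results}\label{proofs}

In this section $C$ and $c$ are positive constants that depend only on $n$. We first collect the facts about quaternionic Hessians that are needed for Lemma \ref{nik}.

For a smooth real function $\phi$ on a domain in $\HH^n$ and $Z\in\HH^n$, let
$$H\phi(Z)=\sum_{e\in\{1,\mathbf i,\mathbf j,\mathbf k\}}D^2\phi(Ze,Ze).$$
At a point $q$, this is the Laplacian at $t=0$ of $t\mapsto\phi(q+Zt)$, $t\in\HH$. The form $H\phi$ is given by an $n\times n$ quaternionic Hermitian matrix with trace $\Delta\phi$. Such a matrix has $n$ real eigenvalues, whose product is its Moore determinant. Let $\mathcal D(A_1,\dots,A_n)$ be the symmetric multilinear form with $\mathcal D(A,\dots,A)=\det A$. Then $\mathcal D(A,I,\dots,I)=\frac1n\operatorname{tr}A$. We use three results of Alesker \cite{A1,A2}; for the third see also Zhu \cite{Z}.

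\begin{itemize}
\item[(Q1)] If $A_1,\dots,A_n\geq0$, then $\mathcal D(A_1,\dots,A_n)\geq0$. Hence $\mathcal D$ is increasing in each argument on nonnegative matrices.
\item[(Q2)] For smooth $\phi_2,\dots,\phi_n$, the operator $\mathcal L\phi=\mathcal D(H\phi,H\phi_2,\dots,H\phi_n)$ is formally self-adjoint.
\item[(Q3)] If $\mathcal B\subset\HH^n$ is a Euclidean ball and $U\in C^\infty(\overline{\mathcal B})$ is positive, there is $\psi\in C^\infty(\overline{\mathcal B})$ with $H\psi\geq0$ and $\det H\psi=U$ in $\mathcal B$, and $\psi=0$ on $\partial\mathcal B$.
\end{itemize}

The operator in (Q2) has only second order terms, so its self-adjointness means that $\mathcal L=\operatorname{div}(\mathbf a\nabla)$ for a real symmetric matrix field $\mathbf a$. If $H\phi_2,\dots,H\phi_n\geq0$, then $\mathbf a\geq0$, by (Q1) applied to squares of linear functions.

Write points of $\HH^n$ as $(t,z)\in\HH\times\HH^m$. A shear $(t,z)\mapsto(t,z+a+Wt)$ with $a,W\in\HH^m$ preserves the condition $H\phi\geq0$. It also preserves $\det H\phi$, since $(\det H\phi)^4$ is the determinant of $H\phi$ as a real quadratic form. The arithmetic-geometric mean inequality for the eigenvalues of the sheared form gives
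\begin{equation}\label{amgm}
H\phi(1,W)+\Delta_z\phi\geq n(\det H\phi)^{1/n}\qquad\text{if }H\phi\geq0.
\end{equation}

We now prove the theorem, assuming the lemma.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $f\geq0$ and $\|\nu\|=1$. We may also assume $\delta\leq\frac1{100}$, since otherwise $|\Omega|\leq C$. After splitting $\nu$ into boundedly many pieces and rotating, we may suppose that $\nu$ is supported in $B(e_1,\frac1{100})$. Use the chart $v\mapsto(1,v)/|(1,v)|$ to regard $\nu$ as a measure on $\R^m$, and put
$$\omega_l(v)=\delta^{-m}\nu(\{v':|v'-v|<l\delta\}),\qquad l=2,3.$$
These functions are supported in $|v|\leq1$ and have integral at most $C$. For $j\in\Z$ let
\begin{align*}
K_j(s,x)&=2^{-jn}\one_{[2^{j-1},2^j]}(s)\,\omega_2(x/s),\\
\widetilde K_j(s,x)&=2^{-jn}\one_{[2^{j-2},2^{j+1}]}(s)\,\omega_3(x/s).
\end{align*}
The kernel $\Omega(s,x)$ vanishes for $s\leq0$ and is bounded by $C\omega_2(x/s)$ for $s>0$. Therefore $M_\Omega f\leq C\sup_jK_j*f$. Moreover $\|\widetilde K_j\|_{L^1}\leq C$ and
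\begin{equation}\label{stable}
K_j(y)\leq\widetilde K_j(y')\qquad\text{whenever }|y-y'|\leq\delta2^{j-3}.
\end{equation}

\emph{Step 1: reduction to finitely many scales.} Let $N=\lceil\log_2(8\sqrt n/\delta)\rceil$. We claim that it is enough to prove
\begin{equation}\label{window}
\Big|\Big\{\max_{j\in J}K_j*F>\lambda\Big\}\Big|\leq CN^{1/n'}\frac{\|F\|_{L^1}}\lambda
\end{equation}
for $F\geq0$ and every set $J$ of $2N$ consecutive integers.

Let $\{Q\}$ be the dyadic Calder\'on-Zygmund cubes of $f$ at height $\lambda$, and fix $j$. The part of $f$ outside the cubes contributes at most $C\lambda$ to $K_j*f$. If $\ell(Q)\leq2^{j-N}$, then \eqref{stable} gives $K_j*(f\one_Q)\leq2^n\lambda\,\widetilde K_j*\one_Q$, so these cubes together also contribute at most $C\lambda$. If $\ell(Q)\geq2^j$, then $K_j*(f\one_Q)$ is supported in $3Q$.

Let $F_k$ be the sum of $f\one_Q$ over the cubes with $2^{kN}\leq\ell(Q)<2^{(k+1)N}$. The remaining cubes, those with $2^{j-N}<\ell(Q)<2^j$, occur only in the functions $F_k$ with $kN<j<(k+2)N$. There are at most two such $k$. Thus, outside $\bigcup3Q$,
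$$M_\Omega f\leq C\lambda+C\sup_k\max_{kN<j<(k+2)N}K_j*F_k.$$
Since $|\bigcup3Q|\leq C\|f\|_{L^1}/\lambda$ and $\sum_k\|F_k\|_{L^1}\leq\|f\|_{L^1}$, the claim follows.

\emph{Step 2: passing to tubes.} By dilation we may take $J=\{N,\dots,3N-1\}$ in \eqref{window}, so that $\delta2^{j-3}\geq1$ for $j\in J$. Define
\begin{align*}
T_{j,v}(y)&=\{y+(s,sv+b):0\leq s\leq2^{j+1},\ |b|\leq1\},\\
T^*_{j,v}(y)&=\{y+(s,sv+b):|s|\leq2^{j+1},\ |b|\leq2\}.
\end{align*}
Average \eqref{stable} over the translations by $(0,b)$, $|b|\leq1$, and change variables by $x=sv$. For every measurable set $A$ this gives
\begin{equation}\label{tubes}
\int_AK_j(y'-y)\,dy'\leq C\int_{\R^m}2^{-j}|A\cap T_{j,v}(y)|\,\omega_3(v)\,dv.
\end{equation}
Let $E_j$, $j\in J$, be disjoint compact sets with $K_j*F>\lambda$ on $E_j$, and put $E=\bigcup_jE_j$. By inner regularity it suffices to bound $|E|$ by the right side of \eqref{window}. Consider the continuous function
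$$\mathcal S(y)=\sup_{|v|\leq1}\sum_{j\in J}2^{-j}|E_j\cap T^*_{j,v}(y)|.$$
For $s_0\in\R$ put
$$g_{s_0}(s,x)=\sum_{j\in J}\frac{|s|}{2^{j+1}}\,\one_{\{1\leq|s|\leq2^{j+1}\}}\,\one_{E_j}(s_0+s,x).$$
Because the sets $E_j$ are disjoint, $0\leq g_{s_0}\leq1$. Also
$$\mathcal S(s_0,a)\leq C+2\,\mathcal Ng_{s_0}(a),\qquad\int_\R\iint g_{s_0}(s,x)\,\frac{dx\,ds}{|s|}\,ds_0\leq2|E|.$$
Apply Lemma \ref{nik} with $R=2^{3N}$, use $g_{s_0}^n\leq g_{s_0}$, and integrate in $s_0$. For $\Lambda$ larger than a dimensional constant we obtain
$$|\{\mathcal S>\Lambda\}|\leq CN^{n-1}\Lambda^{-n}|E|.$$
Take $\Lambda$ to be a large constant multiple of $N^{1/n'}$. Then $E'=E\cap\{\mathcal S\leq\Lambda\}$ satisfies $|E'|\geq|E|/2$.

\emph{Step 3: a bound at every point.} We claim that for \emph{every} $y\in\R^n$ and $|v|\leq1$,
\begin{equation}\label{every}
\sum_{j\in J}2^{-j}|E_j\cap E'\cap T_{j,v}(y)|\leq\Lambda.
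\end{equation}
If no tube $T_{j,v}(y)$ meets $E'$, there is nothing to prove. Otherwise let $j_0\in J$ be the least index for which one does, and choose $y^*\in E'\cap T_{j_0,v}(y)$. The terms with $j<j_0$ vanish. For $j\geq j_0$ we have $T_{j,v}(y)\subseteq T^*_{j,v}(y^*)$. Hence the sum is at most $\mathcal S(y^*)\leq\Lambda$. (A similar change of base point is used in \cite[Lemma 2.4]{ZJ}.)

By \eqref{tubes} and \eqref{every},
$$\frac\lambda2|E|\leq\sum_{j\in J}\int_{E_j\cap E'}K_j*F=\int F(y)\sum_{j\in J}\int_{E_j\cap E'}K_j(y'-y)\,dy'\,dy\leq C\Lambda\|F\|_{L^1}.$$
This proves \eqref{window}.
\end{proof}

It remains to prove the lemma. We lift $g$ to a thin subset of $\HH^n$ and solve a Monge-Amp\`ere equation there. The solution is small in an $L^n$ sense near $t=0$, while a Green formula along each line shows that it dominates $\mathcal Ng$.

\begin{proof}[Proof of Lemma \ref{nik}]
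On a ball of radius $R$, the function $\mathcal Ng$ depends only on the values of $g$ with $x$ in the triple of that ball. By a covering argument we may therefore assume that $g$ is supported in $|x|\leq3R$, and estimate only the measure of
$$X=\{a\in\R^m:|a|\leq R,\ \mathcal Ng(a)>\Lambda\}.$$
Write $\|g\|^n=\iint g^n\,dx\,ds/|s|$. We may assume that this is positive.

\emph{Step 1: the equation.} Put $w=R^{-3}$. Write $q=(t,z)\in\HH^n$ as
$$t=u+\tau\jj,\qquad z=\xi+\eta\jj,\qquad u,\tau\in\C,\quad\xi,\eta\in\C^m,$$
and let $\varrho=(|\tau|^2+|\eta|^2)^{1/2}$. Define $G(q)=g(\re u,\re\xi)$ if
\begin{equation}\label{region}
|\im u|\leq|\re u|,\qquad|\im\xi|\leq3R,\qquad|\tau|\leq w,\qquad|\eta|\leq2w,
\end{equation}
and $G(q)=0$ otherwise. Then $G$ is upper semicontinuous and has compact support in $\mathcal B=\{|q|<20R\}$.

Let $h(t)$ be the convolution of $|t|^{-2}$ with a smooth radial probability density supported in $\{|t|\leq w\}\subset\HH$. Then $h=|t|^{-2}$ for $|t|\geq w$, and $0<h\leq|t|^{-2}$ and $|\nabla h|\leq2|t|^{-3}$ everywhere. The function $\gamma=-\Delta h$ is nonnegative, is supported in $|t|\leq w$, and has integral $4\pi^2$. We also regard $h$ as a function on $\HH^n$, where $-Hh(Z)=\gamma(t)|Z_1|^2\geq0$.

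Integrating out the variables in \eqref{region} gives $\int hG^n\leq CR^mw^{2n}\|g\|^n$. Let $\varepsilon=w^2R^{-2}$. Approximating $G^n$ from above, choose $U\in C^\infty(\overline{\mathcal B})$ such that $G^n<U\leq2$, such that $U\leq\varepsilon^n$ where $\varrho\geq3w$, and such that
\begin{equation}\label{mass}
\int_{\mathcal B}hU\leq CR^mw^{2n}\|g\|^n.
\end{equation}
Let $\psi$ be given by (Q3). It is subharmonic and vanishes on $\partial\mathcal B$, so $\psi\leq0$.

We also need the function
$$\phi_0=\log\frac{w^2+\varrho^2}{w^2+400R^2},$$
which satisfies $-C\log R\leq\phi_0\leq0$ on $\mathcal B$. It depends only on $(\tau,\eta)\in\C^n$. Thus for $Z=Y_1+Y_2\jj$ with $Y_1,Y_2\in\C^n$ we have $H\phi_0(Z)=L(Y_1)+L(Y_2)$, where $L(Y)=D^2\phi_0(Y,Y)+D^2\phi_0(iY,iY)$ is the Levi form in $(\tau,\eta)$. The usual computation of this form gives
\begin{equation}\label{levi}
H\phi_0\geq\frac{4w^2}{(w^2+\varrho^2)^2}\,I.
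\end{equation}

Let $\phi=50w^2\phi_0+\varepsilon(|q|^2-400R^2)$. Then $H\phi\geq8\varepsilon I$ everywhere, and $H\phi\geq2I$ where $\varrho\leq3w$. Hence $\det H\phi>U$ in $\mathcal B$. At an interior maximum of $\phi-\psi$ we would have $0\leq H\phi\leq H\psi$, which contradicts (Q1). So $\phi\leq\psi$, and
\begin{equation}\label{crude}
\|\psi\|_\infty\leq Cw^2\log R.
\end{equation}

\emph{Step 2: an upper bound for $|\psi|$.} We integrate by parts as B\l ocki \cite{B} does for the complex Monge-Amp\`ere operator. For $1\leq k\leq n$ let
$$I_k=\int_{\mathcal B}(-\psi)^k\,\mathcal D\big(-Hh,H\phi_0[k-1],H\psi[n-k]\big),$$
where $A[l]$ means that $A$ is repeated $l$ times. All the integrands are nonnegative by (Q1).

For $k\geq2$ consider
$$\mathcal L=\mathcal D\big(H\,\cdot\,,-Hh,H\phi_0[k-2],H\psi[n-k]\big)=\operatorname{div}(\mathbf a\nabla).$$
Since $\mathbf a\geq0$, we have $\mathcal L\big((-\psi)^k\big)\geq-k(-\psi)^{k-1}\mathcal L\psi$. Both $(-\psi)^k$ and its gradient vanish on $\partial\mathcal B$, and $\phi_0\leq0$. Therefore
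$$I_k=\int_{\mathcal B}(-\psi)^k\mathcal L\phi_0=\int_{\mathcal B}\phi_0\,\mathcal L\big((-\psi)^k\big)\leq k\|\phi_0\|_\infty I_{k-1}.$$
For $k=1$ take instead $\mathcal L=\mathcal D(H\,\cdot\,,H\psi[n-1])=\operatorname{div}(\mathbf a\nabla)$. On $\partial\mathcal B$ the gradient of $\psi$ is a nonnegative multiple of the outer normal $\mathbf n$. Hence
$$\int_{\mathcal B}hU-I_1=\int_{\mathcal B}(h\mathcal L\psi-\psi\mathcal Lh)=\int_{\partial\mathcal B}h\,\mathbf a\nabla\psi\cdot\mathbf n\geq0.$$
It follows that $I_n\leq C(\log R)^m\int hU$. On the other hand, \eqref{levi} and (Q1) give
$$I_n\geq cw^{-2m}\int_{\mathcal B\cap\{|\eta|\leq3w\}}|\psi|^n\gamma(t)\,dq.$$

Let $\mathcal A=\{a\in\C^m:|\re a|\leq R,\ |\im a|\leq R\}$. For $a\in\mathcal A$ put
$$P(a)=w^{-2m}\int_{\HH}\gamma(t)\int_{|\xi-a|\leq5}\int_{|\eta|\leq3w}|\psi(t,\xi+\eta\jj)|\,d\eta\,d\xi\,dt.$$
H\"older's inequality, Fubini's theorem, and \eqref{mass} yield
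\begin{equation}\label{upper}
\int_{\mathcal A}P(a)^n\,da\leq CI_n\leq C(\log R)^mR^mw^{2n}\|g\|^n.
\end{equation}

\emph{Step 3: averaging around a line.} Fix $a\in\mathcal A$ and $v\in\R^m$ with $|v|\leq1$. Put $\Psi(t,z)=\psi(t,z+a+vt)$, so that $H\Psi\geq0$ and $\det H\Psi(t,z)=U(t,z+a+vt)$. Let
$$r(\tau)=w^{1/2}(w^2+|\tau|^2)^{1/4},\qquad p(\tau)=r^2\Delta\log r=\frac{w^3}{(w^2+|\tau|^2)^{3/2}}.$$
These functions satisfy
\begin{equation}\label{small}
|\nabla r|^2+p\leq\frac{2w}{|\tau|}.
\end{equation}
Fix a smooth function $0\leq\chi\leq1$ on $\C^m$ that equals $1$ on $|\xi|\leq3$ and is supported in $|\xi|\leq4$. For $\zeta\in\C^m$ let $\kappa(\zeta)=(1-|\zeta|^2)_+^2$ and $\kappa_*(\zeta)=\frac16(1-|\zeta|^2)_+^3$, so that $\nabla\kappa_*=-\zeta\kappa$. For $|t|\leq4R$ write
$$\langle V\rangle=\iint V\big(t,\xi+r(\tau)\zeta\jj\big)\chi(\xi)\kappa(\zeta)\,d\xi\,d\zeta,$$
where $V$ may also depend on $\zeta$. Define $\langle V\rangle_*$ in the same way with $\kappa_*$ in place of $\kappa$. Set
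$$\Phi(t)=\langle\Psi\rangle\leq0.$$
Only values of $\psi$ inside $\mathcal B$ occur here. We compute the Laplacian of $\Phi$.

Write $u=u_1+iu_2$, $\tau=\tau_1+i\tau_2$, and $r_l=\partial r/\partial\tau_l$. For $Y\in\C^m$ let $\partial^\xi_Y$ and $\partial^\eta_Y$ be the real derivatives in the direction $Y$ in the variables $\xi$ and $\eta$. The vector $Y$ is held fixed when these derivatives are composed. Take
$$W=(r_1-ir_2)\zeta\in\C^m.$$
By the definition of $H$ we have $H\Psi(1,W)=L_1+L_2$, where
\begin{align*}
L_1&=(\partial_{u_1}+\partial^\xi_W)^2\Psi+(\partial_{u_2}+\partial^\xi_{iW})^2\Psi,\\
L_2&=(\partial_{\tau_1}+\partial^\eta_W)^2\Psi+(\partial_{\tau_2}+\partial^\eta_{iW})^2\Psi.
\end{align*}
Expanding the second expression gives
\begin{multline*}
L_2=\Delta_\tau\Psi+2(r_1\partial_{\tau_1}+r_2\partial_{\tau_2})\partial^\eta_\zeta\Psi+|\nabla r|^2(\partial^\eta_\zeta)^2\Psi\\
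+2(r_1\partial_{\tau_2}-r_2\partial_{\tau_1})\partial^\eta_{i\zeta}\Psi+|\nabla r|^2(\partial^\eta_{i\zeta})^2\Psi.
\end{multline*}
By the chain rule, $\Delta_\tau\Phi$ is the bracket of the first three terms plus $\Delta r\,\langle\partial^\eta_\zeta\Psi\rangle$.

The weight $\kappa$ is invariant under $\zeta\mapsto e^{i\vartheta}\zeta$. Differentiating once and twice in $\vartheta$ shows that, for any smooth function $V$ of $q$,
$$\langle\partial^\eta_{i\zeta}V\rangle=0,\qquad\langle(\partial^\eta_{i\zeta})^2V\rangle=\frac1r\langle\partial^\eta_\zeta V\rangle.$$
An integration by parts in $\zeta$ gives $\langle\partial^\eta_\zeta\Psi\rangle=r\langle\Delta_\eta\Psi\rangle_*$. Consequently
$$\Delta_\tau\Phi=\langle L_2\rangle+\Big(\Delta r-\frac{|\nabla r|^2}r\Big)\langle\partial^\eta_\zeta\Psi\rangle=\langle L_2\rangle+p\,\langle\Delta_\eta\Psi\rangle_*.$$
Neither $r$ nor $W$ depends on $u$, and $\Delta_u\Phi=\langle\Delta_u\Psi\rangle$. Comparing this with $\langle L_1\rangle$, we arrive at
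\begin{equation}\label{laplace}
\Delta\Phi=\Pi-\partial_{u_1}e_1-\partial_{u_2}e_2-e_3,\qquad\Pi=\langle H\Psi(1,W)\rangle+p\,\langle\Delta_z\Psi\rangle_*,
\end{equation}
where
\begin{gather*}
e_1=2\langle\partial^\xi_W\Psi\rangle,\qquad e_2=2\langle\partial^\xi_{iW}\Psi\rangle,\\
e_3=\big\langle(\partial^\xi_W)^2\Psi+(\partial^\xi_{iW})^2\Psi\big\rangle+p\,\langle\Delta_\xi\Psi\rangle_*.
\end{gather*}
Every derivative in $e_1,e_2,e_3$ is in $\xi$ and can be moved onto $\chi$. By \eqref{small},
\begin{equation}\label{errors}
|e_1|+|e_2|\leq C\Big(\frac w{|\tau|}\Big)^{1/2}\|\psi\|_\infty,\qquad|e_3|\leq C\frac w{|\tau|}\|\psi\|_\infty.
\end{equation}

Both integrands in $\Pi$ are nonnegative. Suppose now that
\begin{equation}\label{goodt}
1\leq|u_1|\leq R,\qquad|u_2|\leq|u_1|,\qquad|\tau|\leq w.
\end{equation}
Then $p\geq c$ and $r\leq2w$. Restrict the integrals in $\Pi$ to $|\zeta|\leq\frac12$, $|\re\xi|\leq2$, $|\im\xi|\leq1$. There $\chi=1$ and $\kappa,\kappa_*\geq c$, and the point
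$$\big(t,(a+vu+\xi)+(v\tau+r\zeta)\jj\big)$$
satisfies \eqref{region}. So \eqref{amgm} and $U>G^n$ show that, under \eqref{goodt},
\begin{equation}\label{mainterm}
\Pi(t)\geq c\int_{|b|\leq2}g(u_1,\re a+u_1v+b)\,db.
\end{equation}

\emph{Step 4: a lower bound for $|\psi|$.} On the ball $|t|\leq4R$ put $h_0=h-(4R)^{-2}\geq0$. On its boundary $h_0=0$, $\partial_{\mathbf n}h_0<0$, and $\Phi\leq0$. Green's formula therefore gives
$$\int_{|t|\leq4R}h_0\,\Delta\Phi\leq\int\gamma\,|\Phi|\leq CP(a).$$
For the last inequality we used that $|vt|\leq w$ and $w\leq r\leq2w$ on the support of $\gamma$.

Insert \eqref{laplace} and integrate the terms containing $e_1$ and $e_2$ by parts. By \eqref{errors} and \eqref{crude}, the three error terms contribute at most
\begin{multline*}
C\|\psi\|_\infty\int_{|t|\leq4R}\Big(\frac{w^{1/2}}{|t|^3|\tau|^{1/2}}+\frac w{|t|^2|\tau|}\Big)dt\\
\leq Cw^2(\log R)\big((wR)^{1/2}+wR\big)\leq Cw^2.
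\end{multline*}
On the set \eqref{goodt} we have $h_0\geq1/(4u_1^2)$, and for fixed $u_1$ the variables $(u_2,\tau)$ range over a set of measure $2\pi w^2|u_1|$. Hence \eqref{mainterm} gives
$$\int_{|t|\leq4R}h_0\Pi\geq cw^2\int_\R\int_{|b|\leq2}g(s,\re a+sv+b)\,db\,\frac{ds}{|s|}.$$
Since $P(a)$ does not depend on $v$, we conclude that
$$w^2\,\mathcal Ng(\re a)\leq CP(a)+Cw^2,\qquad a\in\mathcal A.$$

If $C_0$ is large enough, it follows that $P(a)\geq cw^2\Lambda$ whenever $\re a\in X$ and $|\im a|\leq R$. By \eqref{upper},
$$|X|\,R^m(w^2\Lambda)^n\leq C(\log R)^mR^mw^{2n}\|g\|^n,$$
which is the desired estimate.
\end{proof}

\begin{remark}
The power $n-1$ in Lemma \ref{nik} cannot be lowered. If $g$ is the indicator of $\{1\leq|s|\leq R,\ |x|\leq3R\}$, then $\mathcal Ng\geq c\log R$ on $|a|\leq R$, while $\|g\|^n\leq CR^m\log R$.
\end{remark}

\section{Consequences for kernels outside $L\log L$}\label{regularity}

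\begin{proof}[Proof of Corollary \ref{kernels}]
Put $\delta_k=2^{-2^k}$. We will show in each case that there are positive measures $\nu_k$ with
\begin{equation}\label{decomp}
|\Omega|\leq\sum_{k\geq0}A_{\delta_k}\nu_k,\qquad\|\nu_k\|\leq C2^{-\alpha k}.
\end{equation}
This is enough. Indeed, let $2\epsilon=\alpha-\frac1{n'}$ and $\lambda_k=(1-2^{-\epsilon})2^{-\epsilon k}\lambda$, so that $\sum_k\lambda_k=\lambda$. Theorem \ref{main} gives
$$|\{M_\Omega f>\lambda\}|\leq\sum_k|\{M_{A_{\delta_k}\nu_k}f>\lambda_k\}|\leq\frac C\lambda\sum_k2^{-\epsilon k}\|f\|_{L^1}.$$

Assume (a), and abbreviate $A_{\delta_k}$ to $P_k$. These operators have zonal kernels, so they commute. Therefore
$$P_k\Omega-P_{k-1}\Omega=P_k(\Omega-P_{k-1}\Omega)-P_{k-1}(\Omega-P_k\Omega).$$
Since $P_k\Omega\to\Omega$ in $L^1$, summing in $k$ gives \eqref{decomp} with
$$\nu_0=|\Omega|+|\Omega-P_1\Omega|,\qquad\nu_k=|\Omega-P_{k-1}\Omega|+|\Omega-P_{k+1}\Omega|\quad(k\geq1).$$

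Assume (b). Assign to $B_i$ the least $k=k(i)\geq0$ with $\delta_k\leq r_i$. Then $\one_{B_i}\leq A_{\delta_k}\one_{2B_i}$ and $2^k\leq C\log(4/r_i)$. So \eqref{decomp} holds with
$$\nu_k=\sum_{k(i)=k}c_i\frac{\one_{2B_i}}{\sigma(B_i)}.$$

Finally, (c) implies (b). We have $|\Omega|\leq2+\sum_{l\geq1}2^{l+1}\one_{\{|\Omega|>2^l\}}$. Cover $\{|\Omega|>2^l\}$ by caps of radius $2^{-dl}$ that are centered in this set and have bounded overlap. Their total measure is at most $CK\sigma(\{|\Omega|>2^l/K\})$. The series in (b) is then bounded by
$$C+C\sum_{l\geq1}2^ll^\alpha\,\sigma(\{|\Omega|>2^l/K\}),$$
which is finite because $\Omega\in L(\log L)^\alpha$.
\end{proof}

\begin{remark}\label{example}
Let $\frac1{n'}<\alpha<1$. For each large $k$ let $\Theta_k$ be any nonempty union of disjoint caps of radius $\delta_k$ with $\sigma(\Theta_k)\leq\delta_k^{1/2}$. The kernel
$$\Omega=\sum_kk^{-2}2^{-\alpha k}\frac{\one_{\Theta_k}}{\sigma(\Theta_k)}$$
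satisfies (b), however the caps are placed. The $k$-th term alone shows that $\int\Omega\log^\beta(2+\Omega)\,d\sigma\geq ck^{-2}2^{(\beta-\alpha)k}$ for large $k$. So $\Omega\notin L(\log L)^\beta$ for any $\beta>\alpha$.
\end{remark}

\section{Orlicz space consequences}\label{size}

When both $f$ and $\Omega$ are bounded, an $L^2$ estimate removes the fine angular structure of $\Omega$. This allows us to apply Theorem \ref{main} under size conditions alone.

\begin{proof}[Proof of Theorem \ref{orlicz}]
Constants may now depend on $\Omega$, $\alpha$, and $\beta$. We may assume $f,\Omega\geq0$. By homogeneity it is enough to find a constant $C_1$ such that
$$|\{M_\Omega f>C_1\}|\leq C\mathcal I,\qquad\text{where }\mathcal I=\int f\log^\beta(e+f).$$
Since $M_\Omega(f\one_{\{f\leq1\}})\leq C$, we may discard the part of $f$ where $f\leq1$.

Let $f_0$ and $\Omega_0$ be the parts of $f$ and $\Omega$ with values at most $2$. For $k\geq1$ let $f_k$ and $\Omega_k$ be the parts with values in $(2^{2^{k-1}},2^{2^k}]$. Then
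$$\|f_k\|_{L^1}\leq C2^{-\beta k}\mathcal I,\qquad\|\Omega_l\|_{L^1}\leq C2^{-\alpha l}.$$
We claim that for $0<\lambda\leq1$,
\begin{equation}\label{three}
|\{M_{\Omega_l}f_k>\lambda\}|\leq\frac C{\lambda^2}\min\big\{2^l,\,2^k,\,2^{\max(k,l)/n'}\big\}\,2^{-\alpha l}\|f_k\|_{L^1}.
\end{equation}

The bound with $2^l$ follows from \eqref{CR} applied to $2^{\alpha l}\Omega_l$.

For the bound with $2^k$, let $M_\theta$ be the one-dimensional maximal operator in the direction $\theta$. Then $M_{\Omega_l}f_k\leq C\int\Omega_l(\theta)M_\theta f_k\,d\sigma(\theta)$. If $c$ is small, the values $M_\theta f_k\leq c\lambda$ contribute at most $\lambda/2$. The weak type $(1,1)$ of $M_\theta$ and the bound $M_\theta f_k\leq2^{2^k}$ give
$$\int_{\{M_\theta f_k>c\lambda\}}M_\theta f_k\leq C\Big(2^k+\log\frac1\lambda\Big)\|f_k\|_{L^1}.$$
Integrating against $\Omega_l$ and using Chebyshev's inequality proves this case.

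For the third bound let $\delta=2^{-8\cdot2^{\max(k,l)}}$. Fix $0\leq\varphi\in C_c^\infty((\frac14,2))$ equal to $1$ on $[\frac12,1]$, and put $K(y)=\Omega_l(y)\varphi(|y|)$. Writing $K^{(j)}=2^{-jn}K(2^{-j}\cdot)$, we have
$$M_{\Omega_l}f_k\leq C\sup_jK^{(j)}*f_k.$$
Let $\rho$ be the normalized indicator of the ball $\{|y|\leq\delta/16\}$ in $\R^n$. In polar coordinates, $K*\rho(y)\leq CA_\delta\Omega_l(y/|y|)\one_{\{|y|\leq3\}}$. Thus
$$\sup_j(K*\rho)^{(j)}*f_k\leq CM_{A_\delta\Omega_l}f_k,$$
and Theorem \ref{main} gives the required bound for this part.

For the remainder $K-K*\rho$, integration by parts in the radial variable shows that
$$|\widehat K(\xi)|\leq C\|\Omega_l\|_\infty\int_{\Sn}\frac{d\sigma(\theta)}{(1+|\theta\cdot\xi|)^2}\leq\frac{C\|\Omega_l\|_\infty}{1+|\xi|}.$$
Also $|1-\widehat\rho(\xi)|\leq C(\delta|\xi|)^{1/2}$. By Plancherel's theorem and the choice of $\delta$,
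$$\sum_j\|(K-K*\rho)^{(j)}*f_k\|_{L^2}^2\leq C\delta\|\Omega_l\|_\infty^2\|f_k\|_\infty\|f_k\|_{L^1}\leq C2^{-\alpha l}\|f_k\|_{L^1}.$$
Chebyshev's inequality completes the proof of \eqref{three}.

If $l\leq k$, the minimum in \eqref{three} is at most $2^{\alpha l+(1-\alpha)k/n'}$. If $k\leq l$, it is at most $2^{\beta k+(1-\beta)l/n'}$. By hypothesis,
$$6\epsilon=\min\Big\{\beta-\frac{1-\alpha}{n'},\ \alpha-\frac{1-\beta}{n'}\Big\}>0.$$
In both cases the right side of \eqref{three} is at most $C\lambda^{-2}2^{-3\epsilon(k+l)}\mathcal I$. Take $\lambda=2^{-\epsilon(k+l)}$. These thresholds have a finite sum over $k,l\geq0$, and the measures of the corresponding sets sum to at most $C\mathcal I$.
\end{proof}

\section{Differentiation and a Sobolev inequality}\label{diff}

The maximal inequalities above give a differentiation theorem.

\begin{corollary}
Suppose either that $\Omega$ is as in Corollary \ref{kernels} and $f\in L^1_{\mathrm{loc}}(\R^n)$, or that $\Omega,\alpha,\beta$ are as in Theorem \ref{orlicz} and $f$ is locally in $L(\log L)^\beta$. Then for almost every $x$,
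$$\lim_{t\to0}\frac1{t^n}\int_{|y|<t}|\Omega(y)|\,|f(x-y)-f(x)|\,dy=0.$$
\end{corollary}

\begin{proof}
We may assume that $f$ has compact support. For any $g\in C_c(\R^n)$, the upper limit is at most $M_\Omega(f-g)(x)+\|\Omega\|_{L^1}|f(x)-g(x)|$. Now use the density of $C_c(\R^n)$ together with Corollary \ref{kernels} or Theorem \ref{orlicz}.
\end{proof}

Finally, we obtain an endpoint Sobolev inequality with a rough operator on the left, in the spirit of \cite{HMP}, for kernels that need not belong to $L\log L$.

\begin{corollary}
If $\Omega$ is as in Corollary \ref{kernels} and $f\in C_c^\infty(\R^n)$, then
$$\|\nabla M_\Omega f\|_{L^{1,\infty}(\R^n)}\leq C\|\nabla f\|_{L^1(\R^n)}.$$
\end{corollary}

\begin{proof}
By sublinearity and Taylor's formula,
$$|M_\Omega f(x+y)-M_\Omega f(x)|\leq|y|\,M_\Omega(|\nabla f|)(x)+C_{f,\Omega}|y|^2.$$
Hence $M_\Omega f$ is Lipschitz and satisfies the analogue of Kinnunen's inequality \cite{K}, namely $|\nabla M_\Omega f|\leq M_\Omega(|\nabla f|)$ almost everywhere. The result follows from Corollary \ref{kernels}.
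\end{proof}

\end{document}
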